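\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\cf}{\mathbf{1}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bphi}{\boldsymbol{\varphi}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
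\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A Pfaffian formula for plectic Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
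Fornea and Gehrmann expressed the $r$-th derivative of an anticyclotomic $p$-adic $L$-function through a plectic point attached to $r$ inert primes. They left open what this point means when the rank of the elliptic curve is smaller than $r$. For CM extensions we show that, in every rank, the plectic point is a Pfaffian regulator built from global Galois cohomology. In analytic rank zero and one the formula is exact: the remaining factor is a toric period or a Heegner point, times an explicit rational number and a root of unity. There is no hypothesis on $p$, on the residual representation, or on the reduction at the other primes above $p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field, $E/F$ a quadratic CM extension and $A_{/F}$ a modular elliptic curve. Primes of multiplicative reduction above $p$ can force the anticyclotomic $p$-adic $L$-function of $A_{/E}$ to vanish, and one wants to express its leading term through the arithmetic of $A$. Two cases are well understood:
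\begin{itemize}
\item exceptional primes that split in $E$ contribute one $\mathcal{L}$-invariant each \cite{BG};
\item a single inert prime produces a Heegner point (\cite{BD98}, \cite{BG}).
\end{itemize}
For a set $S$ of $r$ inert primes, Fornea and Gehrmann construct a plectic point $\PP_S$ by $p$-adic integration. Their main theorem \cite[Theorem A]{FG} is the $p$-adic Gross--Zagier formula
\begin{equation}\label{FGformula}
2^r\cdot\chi\big(\partial^r\mathscr{L}_S(A/E)_\fc\big)=\mathrm{d}\mathrm{rec}_S(\PP_S^-).
\end{equation}
Here $\PP_S^-$ is their plectic invariant, the preimage under Tate's uniformization of the minus part of $\PP_S$. Both sides of \eqref{FGformula} are integrals of the same automorphic measure. Their arithmetic meaning is the subject of conjectures when the rank is at least $r$. For smaller rank, the authors expect $\PP_S\neq0$ but propose no formula \cite[Remark 1.6]{FG}. In this article we find such a formula and prove it. Unlike split primes, inert primes turn out to contribute in pairs.

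\subsection{Plectic Heegner points}\label{setting}
We work in the CM case of the setting of \cite{FG}. Let $p$ be any prime, and let $S=\{\p_1,\dots,\p_r\}$, with $r\ge1$, be a set of primes of $F$ above $p$ that are inert in $E$. We assume that $A$ has multiplicative reduction at each $\p\in S$, with Tate period $q_\p$. The conductor $\mathfrak{f}_A=p_S\n^+\n^-$, where $p_S=\prod_{\p\in S}\p$, is unramified in $E$. The primes dividing $\n^+$ split, and $\n^-$ is a square-free product of inert primes whose number has the parity of $[F:\Q]$.

Let $\chi$ be a ring class character of conductor $\fc$ prime to $\mathfrak{f}_A$. The sign of $L(A/E,\chi,s)$ is then $(-1)^r$. Embed $\Q(\chi)$ in a finite extension $L$ of $\Q_p$, and put $N_\p=\widehat{A}(E_\p)\otimes_{\Z_p}L$.

We call $\Sigma\subseteq S$ \emph{definite} if $|S\setminus\Sigma|$ is even, and \emph{indefinite} otherwise. For definite $\Sigma$, the construction of \cite[Section 4.4]{FG}, with $\n^-p_{S\setminus\Sigma}$ in place of $\n^-$, gives a plectic point
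\[
\PP_\Sigma\in N_\Sigma:=\bigotimes_{\p\in\Sigma}N_\p
\]
attached to $\chi$. If $r$ is even, $\PP_\emptyset\in\Q(\chi)$ is the toric period in Waldspurger's formula for $L(A/E,\chi,1)$. If $r$ is odd, its role is played by the Heegner point $y$ attached to $\chi$.

To each $\Sigma$ we attach a positive rational number $\nu_\Sigma$, defined in \eqref{nu}. It is a Petersson norm or a modular degree, divided by $\prod_{\p\in\Sigma}\ord_\p(q_\p)$. All the ratios $\nu_\Sigma/\nu_{\Sigma'}$ will turn out to be squares in $\Q$. The symbol $\doteq$ means equality up to a factor $\pm\chi(t)$, an ambiguity already present in the choices defining $\PP_\Sigma$.

\subsection{The Pfaffian regulator}\label{regulator}
Put $V=V_p(A)\otimes L$ and $W=V\otimes\chi$. Let $\Sel=\HH^1_f(E,W)$, let $s$ be its dimension, and let $\Sel^S$ be the Selmer group with no condition at $S$.

Complex conjugation $\cc$ exchanges $W$ and $W^*(1)$. Hence Tate's pairing gives a non-degenerate symmetric form $(x,x')_\p=\langle x,x'^{\cc}\rangle_\p$ on $H_\p=\HH^1(E_\p,W)$, for which $N_\p=\HH^1_f(E_\p,W)$ is Lagrangian. The \emph{residue} of $x\in H_\p$ is the linear form $\partial_\p x=(x,\cdot)_\p$ on $N_\p$.

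Choose an isotropic complement to each $N_\p$ and identify it with $N_\p^*$. Then $\bigoplus_\p H_\p=N\oplus N^*$ with $N=\bigoplus_\p N_\p$. By Poitou--Tate duality the image of $\Sel^S$ is Lagrangian. So there is $\Omega\in\wedge^2N$, unique modulo $\loc(\Sel)\wedge N$, such that
\begin{equation}\label{lagr}
\loc(\Sel^S)=\loc(\Sel)\oplus\big\{\Omega(\mu,\cdot)+\mu\ \big|\ \mu\in N^*,\ \mu(\loc\Sel)=0\big\}.
\end{equation}
For $\p\ne\q$ let $\Omega_{\p\q}\in N_\p\otimes N_\q$ be the corresponding component. If $s=0$ it has a simple description. For $\lambda_\p\in N_\p^*$ there is a unique global class with residue $\lambda_\p$ at $\p$ that is finite elsewhere, and $\Omega_{\p\q}(\lambda_\p,\cdot)$ is its localization at $\q$.

\begin{definition}
For $w\in\wedge^s\Sel$, let $\Pf_\Sigma(w)$ be the component in $N_\Sigma$ of
\[
\loc(w)\wedge\exp(\Omega)\ \in\ \wedge^\bullet N=\bigotimes_{\p\in S}\wedge^\bullet N_\p .
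\]
\end{definition}

This does not depend on the choice of $\Omega$, because $\loc(w)\wedge\loc(\Sel)=0$. Nor does it depend on the complements, since changing them alters $\Omega$ by an element of $\bigoplus_\p\wedge^2N_\p$. In terms of the determinant maps of \cite{FG},
\[
\Pf_\Sigma(w)=\sum_{\Sigma'\subseteq\Sigma,\ |\Sigma'|=s}\pm\det\nolimits_{\Sigma'}(w)\otimes\Pf\big(\Omega_{\p\q}\big)_{\p,\q\in\Sigma\setminus\Sigma'}.
\]

\subsection{Derivatives of anticyclotomic $p$-adic $L$-functions}
Our first result computes all the points $\PP_\Sigma$ from a single element $w$.

\begin{thmx}\label{A}
There is $w\in\wedge^s\Sel$ such that $\PP_S=\Pf_S(w)$ and
\[
\PP_\Sigma\doteq\sqrt{\nu_\Sigma/\nu_S}\cdot\Pf_\Sigma(w)\qquad\text{for every definite }\Sigma\subseteq S.
\]
In particular, by \eqref{FGformula},
\[
2^r\cdot\chi\big(\partial^r\mathscr{L}_S(A/E)_\fc\big)=\mathrm{d}\mathrm{rec}_S\big(\Pf_S(w)^-\big).
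\]
\end{thmx}

In analytic rank at most one we determine $w$. This gives an exceptional zero formula for any number of inert primes, in which the Pfaffian takes the place of the product of $\mathcal{L}$-invariants.

\begin{thmx}\label{B}
If $L(A/E,\chi,1)\ne0$, then $r$ is even, $s=0$, and
\[
\PP_S\doteq\sqrt{\nu_S/\nu_\emptyset}\cdot\PP_\emptyset\cdot\Pf\big(\Omega_{\p\q}\big)_{\p,\q\in S}.
\]
If $L(A/E,\chi,\cdot)$ has a simple zero at $1$, then $r$ is odd, $s=1$, and
\[
\PP_S\doteq\sqrt{\nu_S/\nu_\emptyset}\cdot\sum_{i=1}^r(-1)^{i-1}\loc_{\p_i}(y)\otimes\Pf\big(\Omega_{\p\q}\big)_{\p,\q\in S\setminus\{\p_i\}}.
\]
\end{thmx}

The non-vanishing expected in \cite[Remark 1.6]{FG} holds infinitely often, but it can fail for a base change.

\begin{thmx}\label{C}
\textup{(a)} For every $(A,E,S)$ as above there are infinitely many $\chi$ of analytic rank at most one with $\PP_S^-\ne0$. For these, both sides of the formula in Theorem \ref{B} are non-zero.

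\textup{(b)} For $A=X_0(11)$, $F=\Q(\sqrt5)$, $E=F(\sqrt{-3})$, $\chi=1$ and $S$ the two primes above $11$, one has $s=0$ and $\PP_S=0$.
\end{thmx}

\begin{remark}
For $s\geq r$ the tensor $\Omega$ drops out of Theorem \ref{A}, since $\Pf_S=\det$ if $s=r$ and $\Pf_S=0$ if $s>r$. This agrees with \cite[Conjectures 1.3 and 1.5]{FG}. For $s\ge2$ we prove neither that $w$ is non-zero nor that it is rational, and we prove nothing for quadratic extensions that are not CM.
\end{remark}

\subsection{Reciprocity laws and earlier work}
To each indefinite $\Sigma$ we attach a global class $\kappa_\Sigma$, a mixed derivative of Heegner classes in a Hida family. We prove two reciprocity laws for it (Theorem \ref{laws}). Its localization at $\p\in S\setminus\Sigma$ is $\PP_{\Sigma\cup\{\p\}}$, and its residue at $\p\in\Sigma$ is $\PP_{\Sigma\setminus\{\p\}}$. We also show that $\kappa_\Sigma$ satisfies a Lagrangian local condition at each $\p\in\Sigma$, so that Kolyvagin's method \cite{Kol} applies. The two laws then become the expansion of a Pfaffian along a row.

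The closest earlier work is Fornea's \cite{For}, which develops ideas from \cite{DF}. He constructs classes of the same kind and proves the localization law for $p\ge5$ and large residual image, under further local hypotheses. We give a direct construction and do not compare the two. The new ingredients are the residue law and the Lagrangian condition, which link plectic points with different numbers of primes.

For $F=\Q$, the anticyclotomic part of the residue law goes back to the computation with component groups in \cite{BD97}, which we adapt. The pattern of two laws is that of \cite{BD05}, with primes above $p$ in place of admissible primes. Hern\'andez and Molina \cite{HM} realized the plus part of $\PP_S$ as a derivative in the weight. Heegner classes in Hida families are due to Howard \cite{How}, and derivatives at exceptional zeros are used in a similar way in \cite{GS} and \cite{Ven}. Pfaffians of heights occur in the conjectures of \cite{BD96}, and Clifford relations between higher periods occur over function fields in \cite{LW}. The results of \cite{FG2} and \cite{FG3} concern polyquadratic base changes of rank $r$ and the mock plectic setting over $\Q$.

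\section{Notations and setup}

\noindent\textbf{Galois cohomology.}
Fix $\overline{E}\subset\mathbb{C}$ and embeddings $\overline{E}\to\overline{E}_\p$ for $\p\in S$. We write $\Gal_k$ for the absolute Galois group of a field $k$. Characters of ideles are viewed as Galois characters through the Artin map $\Art$ sending uniformizers to geometric Frobenii. Put $V_\circ=T_p(A)\otimes\OO_L$.

For $\p\in S$ let $\sigma_\p$ generate $\Gal(E_\p/F_\p)$. As $\chi$ is trivial at $\p$, we have $H_\p=\HH^1(E_\p,V)$ and $(x,x')_\p\doteq\langle x,\sigma_\p x'\rangle_\p$. Over $E_\p$, the representation $V$ is the extension of $V^-=L$ by $V^+=L(1)$ with class $q_\p$. We view $\lambda_\p\in N_\p^*$ as a continuous homomorphism $E_\p^\times\to L$ killing $q_\p$. If $x\in H_\p$ has image $x^-\in\HH^1(E_\p,V^-)=\Hom(E_\p^\times,L)$, local class field theory gives
\begin{equation}\label{residue}
\partial_\p x\doteq x^-\circ\sigma_\p .
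\end{equation}

Let $T=E^\times/F^\times$, viewed as a torus over $F$. For $\p\in S$ let $k_\infty/E_\p$ be the totally ramified abelian extension with group $T_\p$. The only proper non-zero subrepresentation of $V|_{\Gal_{E_\p}}$ is $V^+$, so $V$ has no $\Gal_{k_\infty}$-invariants. By Serre's open image theorem it has no $\Gal_{E^{\mathrm{ab}}}$-invariants either. By inflation--restriction, Galois invariant classes over $k_\infty$ or $E^{\mathrm{ab}}$ therefore descend uniquely. The same holds with coefficients in $V_\circ$ or in a deformation of $V$.

We use the following theorem of T.~Liu \cite{Liu}.

\begin{theorem}\label{liu}
Let $k$ be a complete discretely valued field of characteristic $(0,p)$ with perfect residue field, and let $M$ be a $\Z_p$-lattice with a continuous action of $\Gal_k$. Suppose that each $M/p^n$ is a quotient of a lattice in a semistable (resp.\ crystalline) representation with Hodge--Tate weights in $\{0,1\}$. Then $M[1/p]$ is semistable (resp.\ crystalline).
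\end{theorem}

\medskip\noindent\textbf{Algebraic groups.}
For $\Sigma\subseteq S$ let $B^\Sigma$ be the quaternion algebra of discriminant $\n^-p_{S\setminus\Sigma}$. It is totally definite if $\Sigma$ is definite, and otherwise it splits at exactly one real place, the given one. Let $G^\Sigma$ be its group of units modulo center.

Fix embeddings $\psi\colon E\to B^\Sigma$, the one for $\Sigma=S$ being the optimal embedding of conductor $\fc$ used to define $\PP_S$. At the finite places where two of the algebras are isomorphic we identify them compatibly with $\psi$, and we regard $T$ as a subgroup of each $G^\Sigma$. We write $G(\A^{S,\infty})$ for the common group of adelic points away from $S$.

Put $G_\Sigma=\prod_{\p\in\Sigma}\PGL_2(F_\p)$. Let $G_\Sigma^+$ be the subgroup where all determinants have even valuation, and $\Iw=\prod_{\p\in\Sigma}\Iw_\p$ the Iwahori subgroup. Put $\epsilon(g)=\prod_\p a_\p^{\ord_\p\det g_\p}$, where $a_\p=\pm1$ is the Hecke eigenvalue of $A$. Let $\St_\Sigma$ be the space of continuous functions $\prod_{\p\in\Sigma}\mathbb{P}^1(F_\p)\to L$, modulo those constant in some variable, with action twisted by $\epsilon$. It is topologically generated by the characteristic function $\cf_{\OO_\Sigma}$ of $\OO_\Sigma=\prod_{\p\in\Sigma}\OO_\p$.

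Put $\mathcal{H}_\Sigma=\prod_{\p\in\Sigma}(E_\p\setminus F_\p)$. Let $\tau_\psi\in\mathcal{H}_\Sigma$ be the fixed point of $T_\Sigma$ with tangent characters $z\mapsto z/\bar z$. Equivalently, each map $(a,c)\mapsto a-c\tau_{\psi,\p}$ from $F_\p^2$ to $E_\p$ is $E_\p$-linear.

\medskip\noindent\textbf{Congruence subgroups.}
Let $K\subset G^\Sigma(\A^{\Sigma,\infty})$ be the image of the units of the Eichler order of level $\n^+$ fixed in \cite{FG}, maximal at the primes of $S\setminus\Sigma$. Let $K'\subset K$ be obtained by passing to a torsion-free principal congruence subgroup at an auxiliary prime not dividing $p\fc\mathfrak{f}_A$. We call a prime \emph{good} if it is prime to $p\fc\mathfrak{f}_A$ and to this auxiliary prime.

For definite $\Sigma$ put $Y^\Sigma=G^\Sigma(F)\backslash G^\Sigma(\A^\infty)/K'$, a compact space. The class $c_A^\Sigma$ of \cite[Section 3.3]{FG} is a $G_\Sigma$-equivariant map
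\[
f_\Sigma\colon\St_\Sigma\longrightarrow C(Y^\Sigma,L),
\]
and $f_\Sigma(\cf_{\OO_\Sigma})$ is an integer-valued newform.

For indefinite $\Sigma$ and $U\subset G_\Sigma$ compact open, let $X_U$ be the Shimura curve over $F$ of level $UK'$ and $J_U$ its Jacobian. These curves are proper, since $\Sigma\neq S$, and the transition maps are \'etale. Fix a non-zero $K$-invariant homomorphism $\pi_\Sigma\colon J_{\Iw}\to A$, and put $\deg\pi_\Sigma=\pi_\Sigma\pi_\Sigma^\vee\in\Z$. We define
\begin{equation}\label{nu}
\nu_\Sigma\cdot\prod_{\p\in\Sigma}\ord_\p(q_\p)=
\begin{cases}
\sum_{g\in Y^\Sigma/\Iw}f_\Sigma(\cf_{\OO_\Sigma})(g)^2&\text{if $\Sigma$ is definite,}\\
\deg\pi_\Sigma&\text{if $\Sigma$ is indefinite.}
\end{cases}
\end{equation}
Shrinking $K'$ multiplies all the $\nu_\Sigma$ by the same index.

Choose a good prime $\ell_0$ that is trivial in the finite group $\A^{\infty,\times}/F^\times_+(\A^{\infty,\times})^2\,\mathrm{Nrd}(K'\cap G(\A^{S,\infty}))$. The Hecke operator $\eta=\mathsf{T}_{\ell_0}-\Nm\ell_0-1$ kills the geometric $\HH_0$ of every $X_U$, and it kills every function on $Y^\Sigma$ that factors through the reduced norm. Its eigenvalue $\eta_A$ on $A$ is non-zero.

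Finally, $\sum_t$ denotes the cap product with the fundamental class of \cite[Section 4.2]{FG}. It is a sum over representatives $t\in T(\A^{S,\infty})$ of the ring class group $\G_\fc$, each class being counted the same number of times.

\section{Plectic points and Hida families}

Throughout, $\lambda=(\lambda_\p)_{\p\in S}$ is a tuple of non-zero forms $\lambda_\p\in N_\p^*$, and we view elements of $N_\Sigma$ as multilinear functions of $\lambda$. For $\tau,\tau'\in\mathcal{H}_\Sigma$ put
\[
\Delta_{\tau,\tau'}=\bigotimes_{\p\in\Sigma}\big([\tau_\p]-[\tau'_\p]\big),\qquad
\xi_{\tau,\tau'}(x)=\prod_{\p\in\Sigma}\lambda_\p\Big(\frac{x_\p-\tau_\p}{x_\p-\tau'_\p}\Big)\in\St_\Sigma .
\]
Functions on $\mathcal{H}_\Sigma$ are extended linearly to zero-cycles.

\subsection{Plectic points as primitives}
Let $\Sigma$ be definite and $c\in L$. A \emph{primitive} of $cf_\Sigma$ is a map $\cF\colon\mathcal{H}_\Sigma\to C(Y^\Sigma,L)$ such that
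\[
\gamma\cF(\tau)=\cF(\gamma\tau)\quad(\gamma\in G_\Sigma^+),\qquad \eta\cF=\eta_A\cF,\qquad \cF(\Delta_{\tau,\tau'})=cf_\Sigma(\xi_{\tau,\tau'}).
\]
In \cite[Sections 4.3--4.4]{FG} a multiple of $c_A^\Sigma$ is lifted to a tensor product $\mathfrak{E}_\Sigma$ of Breuil's extensions, which receives a map $\widetilde\Phi$ from zero-cycles. Let $\widehat c$ be the lift divided by this multiple, and put
\[
\cF_\Sigma(\tau)(g)=\lambda\big(\widehat c\,(g^\Sigma)(g_\Sigma\widetilde\Phi(\tau))\big).
\]
This is continuous in $g$ because each $\mathfrak{E}_\Sigma/p^n$ is smooth. It is a primitive of $f_\Sigma$, and it is $G_\Sigma$-equivariant up to the sign $\epsilon$. By definition,
\begin{equation}\label{defP}
\PP_\Sigma(\lambda)=\sum\nolimits_t\chi(t)\,\cF_\Sigma(\tau_\psi)(t).
\end{equation}

\begin{lemma}\label{unique}
The only primitive of $cf_\Sigma$ is $c\cF_\Sigma$.
\end{lemma}
\begin{proof}
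We may assume $c=0$. We show by descending induction on $\Sigma'\subseteq\Sigma$ that $\cF$ kills every tensor product $D$ of divisors which have degree zero at the primes of $\Sigma'$. For $\Sigma'=\Sigma$ this is the hypothesis. Otherwise pick $\p\in\Sigma\setminus\Sigma'$. By induction $\cF(\gamma D-D)=0$ for $\gamma\in G_\p^+$, so $\cF(D)$ is $G_\p^+$-invariant. By strong approximation it factors through the reduced norm. Thus it is killed by $\eta$, and it vanishes.
\end{proof}

\subsection{The Hida family}
From now until Section \ref{final}, $\Sigma$ is indefinite. Put $\cM=\varprojlim_UT_p(J_U)$. Let $M$ be a topological module with actions of $\Gal_F$ and of the good Hecke operators. We write $\cA(M)$ for the $G_\Sigma$-module of continuous $K$-invariant homomorphisms $\cM\to M$ commuting with both actions.

\begin{lemma}\label{level}
Suppose $\eta$ is invertible on $M$ and $\phi\in\cA(M)$ is fixed by a compact subgroup $U_0\subset G_\Sigma$. Then $\phi$ factors through a unique Hecke equivariant map on $\cM(U_0)=\varprojlim_{U\supset U_0}T_p(J_U)$.
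\end{lemma}
\begin{proof}
By the Hochschild--Serre sequence, the kernel and cokernel of the map from the coinvariants $\cM_{U_0}$ to $\cM(U_0)$ come from group homology with coefficients in $\HH_0$. They are therefore killed by $\eta$.
\end{proof}

Let $U_1(n)$ consist of the classes of integral matrices that are upper unipotent modulo $p_\Sigma^n$. Let $\MM$ be the module of $K$-coinvariants of the $\Sigma$-ordinary part of $\varprojlim_nT_p(J_{U_1(n)})$. It is a module over $\Lambda=\Z_p[[\OO_\Sigma^\times]]$. We use Hida's control theorem \cite{Hida}: $\MM$ is finite over $\Lambda$, and $\MM[1/p]$ is projective over $\Lambda[1/p]$. Its fibre at a finite order character is the corresponding part of $V_p(J_{U_1(n)})$ for large $n$, and that of $V_p(J_\Iw)$ for the trivial character. Nothing is needed at the other primes above $p$, because one ordinary projector already kills $\HH_0$ and $\HH_2$ of the curves. For $\Sigma=\emptyset$ the statement is trivial.

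Let $\mathbb{T}\subset\mathrm{End}_\Lambda(\MM)$ be the $\Lambda$-algebra generated by the good Hecke operators and by the operators $\mathsf{U}_a$ attached to $\mathrm{diag}(a,1)$, for $0\ne a\in\OO_\p$ and $\p\in\Sigma$. Define characters $\delta_\p\colon F_\p^\times\to\mathbb{T}^\times$ by $\delta_\p(a)=a_\p^{\ord_\p a}\mathsf{U}_a$. Put $\cT=\mathbb{T}\widehat\otimes\OO_L[[T_\Sigma]]$, let $\omega_\p\colon T_\p\to\cT^\times$ be the tautological character, and set
\[
\Theta_\p\colon E_\p^\times\to\cT^\times,\qquad\Theta_\p(z)=\omega_\p(z)\,\delta_\p(z\bar z).
\]
Let $(R,\m)$ be the completion of $\cT[1/p]$ at the point given by $A$ and the trivial character of $T_\Sigma$. Put $\VV=\MM\otimes_{\mathbb{T}}R$. Maps into $R$-modules are called continuous if they are $p$-adically continuous modulo each power of $\m$.

By control and multiplicity one, the completion of $\MM[1/p]$ at $A$ is free of rank two over that of $\Lambda[1/p]$, and it deforms $V_p(A)$. By Schur's lemma $\mathbb{T}$ acts on it by scalars. Hence $\VV$ is free of rank two over $R$, and $\pi_\Sigma$ identifies $\VV/\m$ with $V$. Moreover $(\Theta_\p)_\p$ makes $R$ the universal deformation ring of the trivial character of $\prod_{\p\in\Sigma}\OO_{E_\p}^\times$. Thus $R$ is a power series ring over $L$, and the ideals
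\[
I_\p=\big(\Theta_\p(z)-1\ \big|\ z\in\OO_{E_\p}^\times\big)
\]
are generated by disjoint sets of $[E_\p:\Q_p]\ge2$ variables.

Let $D$ be the image of $\cT$ in $R$. It is a domain, finite and torsion-free over a component of $\OO_L[[\OO_\Sigma^\times\times T_\Sigma]]$. So the \emph{classical points}, those lying over finite order characters, are Zariski dense in $\mathrm{Spec}\,D[1/p]$.

\begin{lemma}\label{filtration}
Let $\p\in\Sigma$.
\begin{enumerate}
\item[(a)] The determinant of $\VV$ is $\cyc$. As a $\Gal_{F_\p}$-module, $\VV$ is an extension of free modules of rank one, and the quotient $\VV^-$ has character $a_\p^{\ord_\p}\delta_\p^{-1}$.
\item[(b)] The ideal $I'_\p=(\delta_\p(a)-1\mid a\in F_\p^\times)$ is generated by the $\delta_\p(a)-1$ with $a\in\OO_\p^\times$. In particular $I'_\p\subset I_\p$. Moreover $\Theta_\p(q_\p)\equiv1\pmod{\m I'_\p}$.
\end{enumerate}
\end{lemma}
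\begin{proof}
At classical points, (a) is the description of the Galois representation of a nearly ordinary form of weight two (\cite{Hida}, \cite{Sai}). So the determinant is cyclotomic, and the largest quotient of $\MM\otimes_{\mathbb{T}}D[1/p]$ with the stated character has full support. Its fibre at $A$ is the line $V^-$. As $D$ is a domain, this quotient is free of rank one near $A$.

For (b) we argue as in \cite{GS}. The extension class of $\VV$ lies in $\HH^1(F_\p,R(\delta_\p^2\cyc))$ and reduces to $q_\p$ modulo $\m$. Its reduction modulo $I'_\p$ is killed by the connecting map
\[
\widehat{F}_\p^\times\otimes R/I'_\p=\HH^1\big(F_\p,R/I'_\p(1)\big)\longrightarrow\HH^2\big(F_\p,I'_\p/\m I'_\p(1)\big)=I'_\p/\m I'_\p,
\]
which sends $a$ to $\pm(\delta_\p^2(a)-1)$. Hence $\Theta_\p(q_\p)-1=\delta_\p^2(q_\p)-1$ lies in $\m I'_\p$. Since $\ord_\p(q_\p)\neq0$, Nakayama's lemma gives the first assertion.
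\end{proof}

It follows that $z\mapsto\Theta_\p(z)-1$ induces an isomorphism $N_\p\cong I_\p/\m I_\p$. It also follows that $\Gal_{E_\p}$ acts on the graded pieces of $\WW=\VV\otimes\omega_\p$ by
\begin{equation}\label{characters}
\Theta_\p\cyc\ \text{ on }\WW^+,\qquad\qquad\Psi_\p:=(\Theta_\p\circ\sigma_\p)^{-1}\ \text{ on }\WW^- .
\end{equation}

\subsection{Mixed derivatives}
Let $\mathcal{I}$ be the space of continuous functions $\Phi\colon G_\Sigma\to R$ with
\[
\Phi\Big(g\begin{pmatrix}a&*\\0&1\end{pmatrix}\Big)=\prod_{\p\in\Sigma}\delta_\p(a)\cdot\Phi(g),\qquad\text{with action}\quad(\gamma\Phi)(g)=\epsilon(\gamma)\Phi(\gamma^{-1}g).
\]
Let $\Phi_0\in\mathcal{I}$ be the function supported over $\OO_\Sigma\subset\prod_\p\mathbb{P}^1(F_\p)$ and equal to $1$ on the matrices $\left(\begin{smallmatrix}x&1\\1&0\end{smallmatrix}\right)$ with $x\in\OO_\Sigma$. It is fixed by $\left(\begin{smallmatrix}1&\OO_\Sigma\\0&1\end{smallmatrix}\right)$, and its $\mathsf{U}_a$-eigenvalue is $a_\p^{\ord_\p a}\delta_\p(a)$. The projection $\cM\to\MM$ has the same two properties.

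Emerton's adjunction \cite[Theorem 4.4.6]{Em} says that, over a finite local ring, any vector with these two properties in a smooth representation is the image of $\Phi_0$ under a unique equivariant map from the induced representation. We apply it over the finite quotients of $D$, pass to the limit and extend scalars. This gives an $R[G_\Sigma]$-linear map
\[
\bphi\colon\mathcal{I}\longrightarrow\cA(\VV)
\]
sending $\Phi_0$ to the projection. It sends $D$-valued functions to maps with values in the image $\VV_D$ of $\MM\otimes_{\mathbb{T}}D$.

\begin{lemma}\label{constants}
Modulo $I'_\p$, the map $\bphi$ kills the functions that are constant in the $\p$-variable.
\end{lemma}
\begin{proof}
These functions are topologically generated under $G_{\Sigma\setminus\{\p\}}$ by $1\otimes\Phi_0^\p$, where $\Phi_0^\p$ is the part of $\Phi_0$ away from $\p$. Consider its image in $\cA(\VV/(I'_\p+\m^j))$. By Lemma \ref{level} it factors through the analogue of $\MM$ with level $\PGL_2(\OO_\p)$ at $\p$, ordinary at $\Sigma\setminus\{\p\}$. If it were non-zero, Nakayama's lemma and control would show that the eigensystem of $A$ occurs in level prime to $\p$. This is false.
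\end{proof}

In particular $\bphi$ reduces modulo $\m$ to a map $\varphi\colon\St_\Sigma\to\cA(V)$ with $\varphi(\cf_{\OO_\Sigma})=\pi_\Sigma$. For $\tau\in\mathcal{H}_\Sigma$ define $v_\tau=\bigotimes_\p v_{\tau_\p}\in\mathcal{I}$ by
\[
v_{\tau_\p}\begin{pmatrix}a&b\\c&d\end{pmatrix}=\Theta_\p(a-c\tau_\p)\,\delta_\p(ad-bc)^{-1}.
\]
The restriction of $v_{\tau_{\psi,\p}}$ to $T_\p$ is $\omega_\p$, so $T_\p$ acts on $v_{\tau_\psi}$ by $\omega_\p^{-1}$.

Since $v_{\tau_\p}\equiv1\pmod{I_\p}$, Lemma \ref{constants} shows that $\bphi(v_\tau)$ takes values in $\bigcap_\p I_\p\VV=(\prod_\p I_\p)\VV$. Map $R$ to $R_\lambda=L[[t_\p\mid\p\in\Sigma]]$ by sending $\Theta_\p(z)$ to $\exp(t_\p\lambda_\p(z))$ for units $z$. By Lemma \ref{filtration}(b) we then have $\Theta_\p(z)\equiv1+t_\p\lambda_\p(z)\pmod{t_\p\m}$ for all $z\in E_\p^\times$. Put $t_\Sigma=\prod_{\p\in\Sigma}t_\p$ and define $\phi_\lambda(\tau)\in\cA(V)$ by
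\[
\bphi(v_\tau)\equiv t_\Sigma\cdot\phi_\lambda(\tau)\pmod{t_\Sigma\m}\qquad\text{over }R_\lambda.
\]

\begin{lemma}\label{derivative}
The map $\phi_\lambda(\tau)$ is multilinear in $(\lambda_\p)_{\p\in\Sigma}$. It satisfies $\gamma\phi_\lambda(\tau)=\phi_\lambda(\gamma\tau)$ for $\gamma\in G_\Sigma^+$, and $\phi_\lambda(\Delta_{\tau,\tau'})=\varphi(\xi_{\tau,\tau'})$.
\end{lemma}
\begin{proof}
The first claim holds because $\prod I_\p/\m\prod I_\p=N_\Sigma$. The second holds because $\gamma v_\tau$ is a multiple of $v_{\gamma\tau}$ by an element of $1+\m$. For the third, note that
\[
v_{\tau_\p}-v_{\tau'_\p}=v_{\tau'_\p}\cdot\Big(\Theta_\p\Big(\frac{x-\tau_\p}{x-\tau'_\p}\Big)-1\Big),\qquad x=a/c.\qedhere
\]
\end{proof}

\subsection{Global classes}
Let $h$ be the fixed point of $T$ in $\mathbb{C}\setminus\mathbb{R}$ with tangent character $z/\bar z$. For $g\in G(\A^{S,\infty})$ consider the CM point $x_g=[h,g]$ of the tower $(X_U)_U$. Shimura's reciprocity law reads
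\[
\Art(t)[h,g]=[h,tg]\qquad(t\in T(\A^\infty)).
\]
The divisor $\eta x_g$ has degree zero on every geometric component. So it has a Kummer class $\Kum(\eta x_g)$, with coefficients in $\cM$, over the field of definition of $x_g$. Put
\[
z(g)=\eta_A^{-1}\cdot\phi_\lambda(\tau_\psi)_*\Kum(\eta x_g).
\]
As $\phi_\lambda(\tau_\psi)$ is fixed by $KT_\Sigma$, the class $z(g)$ descends to the finite abelian extension of $E$ attached to $(T(\A^{S,\infty})\cap gKg^{-1})T_S$. The primes of $S$ split completely in this extension. We define
\[
\kappa_\Sigma(\lambda)=\sum\nolimits_t\chi(t)\,z(t)\ \in\ \HH^1(E,W).
\]
For $\Sigma=\emptyset$ this is the Kummer class of a Heegner point, which is the point $y$ of the introduction.

\section{Reciprocity laws}

\subsection{Lagrangian local conditions}
For $0\neq\lambda_\p\in N_\p^*$ choose an isotropic $\widetilde\lambda_\p\in H_\p$ with residue $\lambda_\p$, and put
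\[
H_\p(\lambda_\p)=\ker\lambda_\p\oplus L\widetilde\lambda_\p=\big\{x\in H_\p\ \big|\ \partial_\p x\in L\lambda_\p,\ (x,\widetilde\lambda_\p)_\p=0\big\}.
\]
This is a Lagrangian subspace. It is independent of $\widetilde\lambda_\p$, since two isotropic lifts differ by an element of $\ker\lambda_\p$. Let $\Sel_\Sigma(\lambda)\subset\HH^1(E,W)$ be defined by the conditions $H_\p(\lambda_\p)$ at $\p\in\Sigma$ and $\HH^1_f$ elsewhere.

\begin{lemma}\label{local}
Let $\VV$ be a deformation of $V|_{\Gal_{F_\p}}$ to $L[[t]]$ with determinant $\cyc$ and a stable line lifting $V^+$. Let $\WW$ be its twist by a character $T_\p\to1+tL[[t]]$. Assume that \eqref{characters} holds with $\Theta_\p\equiv1+t\lambda_\p\pmod{t^2}$. Let $\bz\in\HH^1(E_\p,\WW)$ be such that $t\bz$ is the image of some $\by\in\HH^1(E_\p,\WW^+)$. Then there is $m\in L$ with
\[
\by(0)=m\cdot q_\p,\qquad\partial_\p\bz(0)\doteq m\lambda_\p,\qquad\bz(0)\in H_\p(\lambda_\p).
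\]
\end{lemma}
\begin{proof}
On cocycles we have $t\bz(g)=\by(g)-(g-1)b$ for some $b\in\WW$. Let $m\in V^-=L$ be the image of $b$. Reducing modulo $t$ gives $\by(0)=mq_\p$. Projecting to $\WW^-$ gives $\bz(0)^-=m\lambda_\p\circ\sigma_\p$, and \eqref{residue} gives the residue.

By local duality $\HH^2(E_\p,\WW^+)=L[[t]]/(t)$. So the only obstruction to lifting a class from $\HH^1(E_\p,V^+)$ to $\HH^1(E_\p,\WW^+)$ is the first-order one, which is $\pm\lambda_\p$. Hence $q_\p$ has a lift, and its image in $\HH^1(E_\p,\WW)$ is of the form $t\bz_1$. By the first part, $\partial_\p\bz_1(0)\doteq\lambda_\p$.

Conjugation by $\sigma_\p$ inverts characters of $T_\p$. Therefore $\langle\cdot,\sigma_\p\cdot\rangle$ defines an $L[[t]]$-valued pairing on $\HH^1(E_\p,\WW)$, and it vanishes on the image of $\HH^1(E_\p,\WW^+)$. Thus $t^2(\bz_1,\bz_1)=t^2(\bz,\bz_1)=0$. So $\bz_1(0)$ is isotropic and orthogonal to $\bz(0)$.
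\end{proof}

\begin{proposition}\label{conditions}
Each class $z(g)$ is finite at the primes not above $\Sigma$, and lies in $H_\p(\lambda_\p)$ at the primes above $\p\in\Sigma$. In particular $\kappa_\Sigma(\lambda)\in\Sel_\Sigma(\lambda)$.
\end{proposition}
\begin{proof}
At primes not above $p$ the local cohomology of $V$ vanishes. Let $v\mid p$ lie outside $\Sigma$. The level at $v$ is fixed, so by \cite{Car2} only finitely many inertial types at $v$ occur in the $J_U$. Also $x_g$ is defined over an extension that is finitely ramified at $v$. Hence there is a finite extension $k$ of the completed maximal unramified extension of $F_v$ over which $x_g$ is rational and $A$ and all $J_U$ are semistable.

Over $k$, the extension of $\Z_p$ by $T_p(J_U)$ defined by $\eta x_g$ is semistable with weights in $\{0,1\}$. An integral multiple of $\phi_\lambda(\tau_\psi)$ factors modulo $p^n$ through some $T_p(J_U)$. By Theorem \ref{liu} the extension defined by $z(g)$ is semistable over $k$. So $z(g)$ lies in $\HH^1_g$, which equals $\HH^1_f$ for an abelian variety \cite[Section 3]{BK}.

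Now let $\p\in\Sigma$. The conjugates of $z(g)$ are the $z(tg)$, so it suffices to treat the chosen prime above $\p$. The point $x_g$ is defined over $k_\infty$, and $\Art(t)x_g=x_gt$ for $t\in T_\p$. Hence $\eta_A^{-1}\bphi(v_{\tau_\psi})_*\Kum(\eta x_g)$ descends to a cocycle $\bz$ on $\Gal_{E_\p}$ with values in $\VV_D[1/p]\otimes\omega_\p\subset\WW$. Let $\bz^-$ be its image in $\WW^-\cong R$.

At a classical point near $A$ in the Zariski topology, $v_{\tau_\psi}$ is a smooth vector. There $\bz$ comes, over a finite extension $k$ of $E_\p$, from a point on a single $J_U$. Such a class lies in $\HH^1_e$, and $\HH^1_e(k,\Q_p)=0$ \cite[Section 3]{BK}. So $\bz^-$ specializes to a coboundary. By density,
\[
(\Psi_\p(g_1)-1)\,\bz^-(g_2)=(\Psi_\p(g_2)-1)\,\bz^-(g_1)\qquad\text{for all }g_1,g_2\in\Gal_{E_\p}.
\]
Thus $\bz^-=(\Psi_\p-1)b$ for some $b\in\mathrm{Frac}(R)$ with $bI_\p\subset R$. Since $R$ is factorial and $I_\p$ has height at least two, $b\in R$.

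Over $R_\lambda$ we have $\bz=t_\Sigma\bz'$ with $\bz'(0)=\loc_\p z(g)$. Some value of $\Psi_\p-1$ is a unit times $t_\p$, so $b$ is divisible by $t_\Sigma/t_\p$. Hence $t_\p\bz'$ has trivial image in $\HH^1(E_\p,\WW^-)$. We set the other variables equal to zero and apply Lemma \ref{local}.
\end{proof}

\subsection{Vanishing cycles}
Let $\p\in S$, and let $\Sigma'=\Sigma\triangle\{\p\}$ be the symmetric difference, a definite set. If $\p\in\Sigma$ we only consider levels $U=\Iw_\p U^\p$ and put $\cM'=\cM(\Iw_\p)$. Otherwise we put $\cM'=\cM$.

We recall the geometry of the curves at $\p$ from \cite{Car}, \cite{BZ} and \cite[Section 1]{Nek12}. Each $X_U$ has a regular split semistable model over $\OO_{E_\p}$. The dual graph is bipartite, which orients its edges. The inverse limit of the sets of edges is $Y^{\Sigma'}$ if $\p\in\Sigma$, and $Y^{\Sigma'}/\Iw_\p$ otherwise. The following descriptions hold compatibly with all changes of level and Hecke actions away from $\p$.
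\begin{itemize}
\item If $\p\notin\Sigma$, then $X_U$ is uniformized over $E_\p$ by Drinfeld's upper half plane. We write its points as $[\tau,g]$ with $g\in Y^{\Sigma'}$, subject to $[\tau,g\gamma]=[\gamma\tau,g]$ for $\gamma\in G_\p^+$.
\item If $\p\in\Sigma$, the edges are the supersingular points. The local equation there is $uv=\varpi_\p$, where $u$ and $v$ are the derivatives of the universal isogeny of formal $\OO_\p$-modules and of its dual. The group $G_\p^+$ acts trivially on the supersingular points of the full tower. The points $x_g$ have supersingular reduction $\bar x_g\in Y^{\Sigma'}$.
\end{itemize}

Let $\XX$ be the first homology of the dual graph. Then $J_U=\widetilde J_U/\XX$ analytically, where $\widetilde J_U$ is an extension of an abelian variety with good reduction by the torus with character group $\XX$. An edge $e$ defines a cocharacter $\iota(e)\in\XX^\vee\subset T_p(J_U)(-1)$, compatibly with push-forward.

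A Galois equivariant map $\phi\colon\cM'\to V$ sends the toric parts into $V^+=L(1)$. So $\phi^\flat=\phi\circ\iota$ is a continuous $L$-valued function on $Y^{\Sigma'}$. By multiplicity one,
\[
\pi_\Sigma^\flat=c_\p\cdot f_{\Sigma'}(\cf_{\OO_{\Sigma'}})\qquad\text{for some }c_\p\in\Q.
\]
The function $\pi_\Sigma^\flat$ is the cycle $\pi_\Sigma^*(1)\in\XX$. By adjunction, its norm for the monodromy pairing is $\deg\pi_\Sigma\cdot\ord_\p(q_\p)$. Therefore
\begin{equation}\label{constant}
\sqrt{\nu_\Sigma/\nu_{\Sigma'}}=
\begin{cases}
|c_\p|&\text{if }\p\notin\Sigma,\\
|c_\p|/\ord_\p(q_\p)&\text{if }\p\in\Sigma.
\end{cases}
\end{equation}
In particular all ratios of the $\nu_\Sigma$ are squares in $\Q$.

\begin{lemma}\label{CM}
There are $t_0\in T(\A^{\p,\infty})$ and $w_\p\in G^{\Sigma'}(F_\p)$ such that for all $t\in T(\A^{S,\infty})$ we have $\bar x_t=t_0tw_\p$ if $\p\in\Sigma$, and $x_t=[w_\p^{-1}\tau_{\psi,\p},\,t_0tw_\p]$ if $\p\notin\Sigma$.
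\end{lemma}
\begin{proof}
By equivariance we may take $t=1$. We pass to the limit over all levels away from $\p$. Choose $z\in E^\times$ with $z/\bar z\ne\pm1$. The point $\bar x_1$, respectively $x_1$, is fixed by the Hecke action of $z$ away from $\p$. If $g_0$ is its adelic coordinate, then $g_0zg_0^{-1}$ agrees away from $\p$ with an element of $G^{\Sigma'}(F)$. By the Skolem--Noether theorem we may change $g_0$ so that this element is $z$. Then $g_0=t_0w_\p$, because the centralizer of $z$ is $T$.

If $\p\notin\Sigma$, we get $x_1=[w_\p^{-1}\tau,t_0w_\p]$ for a fixed point $\tau$ of $z$. The complex uniformization shows that the Hecke action of $z$ on the tangent space at $x_1$ is by $\bar z/z$. The $\p$-adic uniformization shows that it is the inverse of the action of $z$ on the tangent space at $\tau$. So $\tau=\tau_{\psi,\p}$.
\end{proof}

\subsection{The two laws}

\begin{theorem}\label{laws}
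Let $\Sigma$ be indefinite, $\p\in S$ and $\Sigma'=\Sigma\triangle\{\p\}$. Then
\begin{align*}
\lambda_\p\big(\loc_\p\kappa_\Sigma(\lambda)\big)&\doteq\sqrt{\nu_\Sigma/\nu_{\Sigma'}}\cdot\PP_{\Sigma'}(\lambda)&&\text{if }\p\notin\Sigma,\\
\partial_\p\kappa_\Sigma(\lambda)&\doteq\sqrt{\nu_\Sigma/\nu_{\Sigma'}}\cdot\PP_{\Sigma'}(\lambda)\cdot\lambda_\p&&\text{if }\p\in\Sigma.
\end{align*}
The implied factors do not depend on $\lambda$.
\end{theorem}

\begin{proof}[Proof for $\p\notin\Sigma$]
The Kummer classes of points of $J_U(E_\p)$ come from the torus, so their images in $H_\p$ lie in $N_\p$. For $(\tau,\tau_\p)\in\mathcal{H}_{\Sigma'}$ and $g\in Y^{\Sigma'}$ put
\[
\cF(\tau,\tau_\p)(g)=\eta_A^{-1}\lambda_\p\big(\phi_\lambda(\tau)_*\Kum(\eta[\tau_\p,g])\big).
\]
This is continuous in $g$, equivariant under $G^+_{\Sigma'}$, and an eigenfunction of $\eta$ with eigenvalue $\eta_A$.

We use the Manin--Drinfeld theorem in the form given in \cite[Section 2]{Das}. Up to a universal sign, the divisor $[\tau_\p,g]-[\tau'_\p,g]$ lifts to the element of $\XX^\vee\otimes E_\p^\times$ obtained by integrating $(x-\tau_\p)/(x-\tau'_\p)$ multiplicatively. The measure has total mass zero and gives mass $\iota(g\gamma)$ to $\gamma\OO_\p$ for $\gamma\in G_\p^+$.

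On the other hand $\varphi(\xi)^\flat=c_\p f_{\Sigma'}(\xi\otimes\cf_{\OO_\p})$ for all $\xi\in\St_\Sigma$, since both sides are continuous and equivariant and they agree on $\cf_{\OO_\Sigma}$. With Lemma \ref{derivative}, this shows that $\cF$ is a primitive of $\pm c_\p f_{\Sigma'}$. So $\cF=\pm c_\p\cF_{\Sigma'}$ by Lemma \ref{unique}. Lemma \ref{CM} now gives
\[
\lambda_\p(\loc_\p z(t))=\pm c_\p\,\cF_{\Sigma'}(\tau_\psi)(t_0t),
\]
with a sign independent of $t$ and $\lambda$. We conclude by \eqref{defP} and \eqref{constant}.
\end{proof}

\begin{proof}[Proof for $\p\in\Sigma$]
Fix $t\in T(\A^{S,\infty})$ and put $x=x_t$.

\emph{Step 1: reduction to one direction.} By Lemma \ref{derivative} and Proposition \ref{conditions}, the map $\lambda_\p\mapsto\partial_\p z(t)$ is an endomorphism of $N_\p^*$ preserving every line. So it is a scalar, and we may compute it for one $\lambda_\p$. We choose $\lambda_\p$ trivial on $F_\p^\times$.

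Then $\delta_\p=1$ in $R_\lambda$ by Lemma \ref{filtration}(b). For $\tau\in\mathcal{H}_{\Sigma'}$, Lemma \ref{constants} lets us define a bounded $G_\p$-equivariant map $\varphi_\tau\colon\St_\p\to\cA(V)$ by
\[
\bphi(\xi\otimes v_\tau)\equiv t_{\Sigma'}\cdot\varphi_\tau(\xi)\pmod{t_{\Sigma'}\m}.
\]
By Lemma \ref{level}, $\varphi_\tau(\cf_{\OO_\p})$ factors through $\cM'$. The proof of Lemma \ref{derivative} shows that $\tau\mapsto\varphi_\tau(\cf_{\OO_\p})^\flat$ is a primitive of $c_\p f_{\Sigma'}$, so it equals $c_\p\cF_{\Sigma'}$. The element $w_\p$ acts on $f_{\Sigma'}$ by a sign, hence also on $\cF_{\Sigma'}$ by Lemma \ref{unique}. Putting $\phi=\varphi_{\tau_\psi}(\cf_{\OO_\p})$, we obtain from Lemma \ref{CM}
\begin{equation}\label{flat}
\phi^\flat(\bar x)=\pm c_\p\,\cF_{\Sigma'}(\tau_\psi)(t_0t).
\end{equation}
Identify $T_\p$ with $\mathbb{P}^1(F_\p)$ by $u\mapsto u\infty$, and define
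\[
Z\colon\St_\p\to\HH^1(k_\infty,V),\qquad Z(\xi)=\varphi_{\tau_\psi}(\xi)_*\Kum(\eta x).
\]
Then $Z(u\xi)=\Art(u)Z(\xi)$ for $u\in T_\p$. Since $v_{\tau_{\psi,\p}}=\exp(t_\p\lambda_\p)$ on $T_\p$, the class $Z(\lambda_\p)$ is the restriction of $\eta_A\loc_\p z(t)$. By \eqref{defP}, \eqref{constant} and \eqref{flat}, it remains to prove that the descent of $Z(\lambda_\p)$ to $E_\p$ satisfies
\begin{equation}\label{goal}
\partial_\p Z(\lambda_\p)\doteq\frac{\eta_A\,\phi^\flat(\bar x)}{\ord_\p(q_\p)}\cdot\lambda_\p .
\end{equation}
For this we may rescale $\varphi_{\tau_\psi}$ so that it sends integral functions to $V_\circ$-valued maps.

\emph{Step 2: valuations.} Let $k/E_\p$ be finite, with ramification index $e$. Let $\val_k\colon\widetilde J_U(k)\to\XX^\vee$ be the valuation map, normalized by $\ord_k$. Its kernel is the group of integral points.

The modules $T_p(\widetilde J_U)$ are crystalline and $V$ is not. So by Theorem \ref{liu}, $\phi$ maps $\varprojlim T_p(\widetilde J_U)$ into $V^+$. It therefore induces a map on $p$-adic completions
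\[
\phi_*\colon\varprojlim_U\widetilde J_U(k)^\wedge\longrightarrow\HH^1(k,\OO_L(1)).
\]
We claim that $\ord_k\circ\,\phi_*=\phi\circ\val_k$. This is clear on points of the tori. The Kummer extension of an integral point is crystalline. By Theorem \ref{liu}, the image of a compatible system of integral points is then a crystalline class in $\HH^1(k,L(1))$, so it has valuation zero. These two kinds of points generate, which proves the claim.

Let $x'$ be a $k$-rational point of the tower of Iwahori level at $\p$ that reduces to $\bar x$. Let $d\in\frac1e\Z$ be the position of its retraction on the edge $\bar x$, which has length one. By \cite[Theorem 1.3]{BR}, the valuation of a lift of a divisor to $\widetilde J_U(k)$ is given, modulo $e\XX^\vee$, by $e$ times integration along a chain bounding its retraction. The retraction of $\eta x'$ bounds the sum of an integral chain and of the initial segments of length $d$ of the edges in $\eta\bar x$. So that valuation is congruent to $ed\cdot\iota(\eta\bar x)$.

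By compactness the lifts can be chosen compatibly in $U$. Hence $\phi_*\Kum(\eta x')$ is the image of a class $\alpha\in\HH^1(k,\OO_L(1))$ with
\begin{equation}\label{tropical}
\ord_k(\alpha)\equiv ed\cdot\eta_A\,\phi^\flat(\bar x)\pmod{e}.
\end{equation}
The possible $\alpha$ form a coset of $\OO_L\cdot q_\p$, so all of them satisfy \eqref{tropical}.

\emph{Step 3: positions of CM points.} Each oriented edge $\mathbf{e}$ of the Bruhat--Tits tree at $\p$ determines an isogeny of formal $\OO_\p$-modules attached to $x$. Let $d(\mathbf{e})$ be the valuation of its derivative, which is the sum of the valuations of the non-zero points of its kernel. Multiplication by $\varpi_\p$ has derivative $\varpi_\p$. Hence $d(\mathbf{e})+d(\bar{\mathbf{e}})=1$, and the values of $d$ on the edges leaving a vertex add up to $1$. So $d$ is a probability measure on the ends of the tree, that is, on $\mathbb{P}^1(F_\p)$. As $T_\p$ acts on $x$ through Galois, this measure is the Haar measure of $T_\p$.

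Let $U^{(n)}\subset T_\p$ be the image of the units of the order of conductor $\p^n$. Let $k_n\subset k_\infty$ be its fixed field, of degree $e_n=(\Nm\p+1)\Nm\p^{n-1}$. The subset $U^{(n)}$ of $\mathbb{P}^1(F_\p)$ is a disc of measure $1/e_n$. For $n\geq1$ of a suitable parity, to which we restrict, it equals $g_n\OO_\p$ with $g_n\in G_\p^+$.

The image of $xg_n$ at Iwahori level is defined over $k_n$ and reduces to $\bar x$. Its position is congruent to $\pm1/e_n$ modulo $\Z$, with a sign depending only on the orientation. By Step 2, $Z(\cf_{U^{(n)}})=\phi_*\Kum(\eta xg_n)$ comes from a class $\alpha_n\in\HH^1(k_n,\OO_L(1))$ with
\[
\ord_{k_n}(\alpha_n)\equiv\pm\eta_A\,\phi^\flat(\bar x)\pmod{e_n}.
\]

\emph{Step 4: conclusion.} The classes $Z(\cf_{U^{(n)}})$ are compatible under corestriction, by the equivariance of $Z$. By compactness we may choose the $\alpha_n$ compatibly. As $k_\infty/E_\p$ is totally ramified, $\ord_{k_n}(\alpha_n)$ is then independent of $n$. Since $e_n\to0$ in $\Z_p$, it equals $\pm\eta_A\phi^\flat(\bar x)$.

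Specialize the Iwasawa class $(\alpha_n)_n$ at $\omega=\exp(t_\p\lambda_\p)$. We get $\by\in\HH^1(E_\p,V^+[[t_\p]]\otimes\omega)$ with $\ord_\p\by(0)=\pm\eta_A\phi^\flat(\bar x)$. Its image in $\HH^1(E_\p,V[[t_\p]]\otimes\omega)$ restricts over $k_\infty$ to $Z(\omega)=t_\p Z(\lambda_\p)+\cdots$. So this image is $t_\p\bz$, where $\bz(0)$ is the descent of $Z(\lambda_\p)$. Lemma \ref{local}, applied to the constant deformation, gives \eqref{goal}.
\end{proof}

\section{Bounding Selmer groups}

\begin{theorem}\label{kolyvagin}
If $\kappa_\Sigma(\lambda)\neq0$, then it spans $\Sel_\Sigma(\lambda)$.
\end{theorem}

We follow Kolyvagin's method with bounded error terms, as in \cite{Nek07}. We give the argument because our classes do not come from points of $A$, and our local conditions need not be stable under complex conjugation.

\subsection{Derivative classes}
Let $H/E$ be the abelian extension attached to $(T(\A^{S,\infty})\cap K')T_S$. This group meets $T(F)$ trivially. Fix $m\ge1$. A \emph{Kolyvagin prime} is a good prime $\ell\neq\ell_0$, inert in $E$, with an arithmetic Frobenius $\gamma_\ell\in\Gal_F$ that agrees with $\cc$ on $H(A[p^m])$. Then $p^m$ divides $a_\ell$ and $\Nm\ell+1$.

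For a square-free product $n$ of such primes, let $H[n]$ be obtained from $H$ by adding conductor $n$. The group $\Gal(H[n]/H)$ is the product of the inertia groups $\langle\sigma_\ell\rangle$, of order $\Nm\ell+1$, for $\ell\mid n$. The primes of $S$ split completely in $H[n]/E$.

Let $g_n=\prod_{\ell\mid n}g_\ell$, where $g_\ell$ moves the $T_\ell$-fixed vertex of the tree at $\ell$ to a neighbour. The torsion of $\HH^1(H[n],V_\circ)$ is killed by the order $p^a$ of $A(E^{\mathrm{ab}})[p^\infty]$. Let $z_n$ be a fixed non-zero multiple of $z(g_n)$, chosen so that $z_n$ lies in the torsion-free module $p^a\HH^1(H[n],V_\circ)$ for all $n$.

The conjugates of $x_{g_n}$ under $\sigma_\ell$ add up to $\mathsf{T}_\ell x_{g_{n/\ell}}$. By the Eichler--Shimura relation they all reduce, at each prime above $\ell$, to the Frobenius image of $x_{g_{n/\ell}}$ \cite[Section 4]{Nek07}. This holds at every level $U$, and $\phi_\lambda(\tau_\psi)$ is Galois and Hecke equivariant. Writing $\gamma=\gamma_\ell$, we get
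\[
\mathrm{cor}\,z_n=a_\ell z_{n/\ell},\qquad z_n(\mathrm{Fr})\equiv\gamma\,z_{n/\ell}(\mathrm{Fr})\pmod{(\gamma^2-1)V_\circ}.
\]
Here $\mathrm{Fr}\in\Gal_{H[n]}$ is a Frobenius element congruent to $\gamma^2$ modulo inertia. The same relations hold for all conjugates of these classes over $E$.

Put $D_n=\prod_{\ell\mid n}\sum_{i=0}^{\Nm\ell}i\sigma_\ell^i$ and $P=D_nz_n$. For $g\in\Gal_H$ we have $(g-1)P=p^mQ_g$ for a unique $Q_g\in p^a\HH^1(H[n],V_\circ)$. After choosing cocycles, $gP-P-p^mQ_g$ is the coboundary of a unique $b_g\in V_\circ$. Modulo $p^m$, the map $g\mapsto b_g$ is a cocycle on $\Gal_H$ extending $P$. Let
\[
\kappa_n\in\HH^1\big(E,(V_\circ\otimes\chi)/p^m\big)
\]
be the corestriction of its class. Then $\kappa_1$ is the reduction of a fixed non-zero multiple $\kappa$ of $\kappa_\Sigma(\lambda)$.

\begin{lemma}\label{fs}
For $\ell\mid n$ and a lift of $\sigma_\ell$ to the inertia group, $\kappa_n(\sigma_\ell)=\cc\,\kappa_{n/\ell}(\gamma_\ell^2)$.
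\end{lemma}
\begin{proof}
Put $u=D_{n/\ell}z_n$ and $u'=D_{n/\ell}z_{n/\ell}$, so that $p^mQ_{\sigma_\ell}=(\Nm\ell+1)u-a_\ell u'$. Cocycles with values in $V_\circ$ are unramified at $\ell$, so $\sigma_\ell P-P$ vanishes at $\mathrm{Fr}$. Evaluating the definition of $b_{\sigma_\ell}$ at $\mathrm{Fr}$ gives
\[
(\gamma^2-1)b_{\sigma_\ell}\equiv-\big((\Nm\ell+1)\gamma-a_\ell\big)u'(\mathrm{Fr})\pmod{p^m(\gamma^2-1)V_\circ}.
\]
By Cayley--Hamilton, $(\Nm\ell+1)\gamma-a_\ell=\Nm\ell\cdot\gamma^{-1}(\gamma^2-1)$. Since $\gamma^2-1$ is injective on $V_\circ$, we get $b_{\sigma_\ell}\equiv\cc\,u'(\mathrm{Fr})\pmod{p^m}$. Now sum over the conjugates.
\end{proof}

Let $\beta$ be an integral class in $\Sel_\Sigma(\lambda)$. We pair $\kappa_n$ with $\beta^\cc$, computing the local terms over $H$. Above $\p\in\Sigma$ they vanish, because $\p$ splits completely in $H[n]$ and $H_\p(\lambda_\p)$ is isotropic. At the other primes not dividing $n$, the extension $H[n]/H$ is unramified and $P$ lies in the Kummer image by Proposition \ref{conditions}. There the class of $(b_g)$ maps to an unramified class in the cohomology of $A$, and the local term is killed by the order of the component group of $A$.

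Write $\mathrm{e}$ for the Weil pairing. By global duality and Lemma \ref{fs}, there are units $u_\ell$ and an integer $C\ne0$, with $C$ independent of $m$ and $n$, such that
\begin{equation}\label{duality}
C\sum_{\ell\mid n}u_\ell\cdot\mathrm{e}\big(\kappa_{n/\ell}(\gamma_\ell^2),\,\beta(\gamma_\ell^2)\big)\equiv0\pmod{p^m}.
\end{equation}

\subsection{Proof of Theorem \ref{kolyvagin}}
Suppose that $\beta$ is linearly independent from $\kappa$. Put $\mathcal{N}=\Gal_{H(A[p^\infty])}$. By the open image theorem, $W$ is absolutely irreducible and restriction to $\mathcal{N}$ is injective on $\HH^1(E,W)$. So the joint values on $\mathcal{N}$ of $j$ independent classes span $W^j$. They form a subgroup, which is therefore Zariski dense in $W^j$.

For $h\in\mathcal{N}$ and a class $x$, put
\[
\mathrm{ev}_h(x)=x\big((\cc h)^2\big)=x(h)+\cc\,x^\cc(h).
\]
This is additive in $h$. For each $m$, Chebotarev's theorem gives Kolyvagin primes with $\gamma_\ell$ arbitrarily close to $\cc h$. Letting $m\to\infty$ in \eqref{duality} with $n=\ell$, we obtain
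\begin{equation}\label{first}
\mathrm{e}(\mathrm{ev}_h\kappa,\mathrm{ev}_h\beta)=0\qquad\text{for all }h\in\mathcal{N}.
\end{equation}
If $\chi^2\neq1$, then $W\not\cong V\otimes\chi^{-1}$. The joint values of $\kappa,\beta,\kappa^\cc,\beta^\cc$ are then Zariski dense in $V^4$, which contradicts \eqref{first}.

Let $\chi^2=1$, and decompose classes as $x=x^++x^-$ under $\cc$. Then $\mathrm{ev}_h(x)=(1+\cc)x^+(h)+(1-\cc)x^-(h)$. By density, \eqref{first} gives $\kappa^+\otimes\beta^-=\beta^+\otimes\kappa^-$. As $\kappa$ and $\beta$ are independent, they must lie in the same eigenspace, say with sign $\varepsilon$. So $\mathrm{ev}_h$ maps both into the line $V^{\cc=\varepsilon}$.

Choose $h$ with $v=\mathrm{ev}_h\kappa\ne0$, and replace $\beta$ by a non-zero integral combination of $\beta$ and $\kappa$ with $\mathrm{ev}_h\beta=0$. Choose $h'\in\mathcal{N}$ with $v'=\mathrm{ev}_{h'}\beta\neq0$, and $g\in\Gal_H$ with $v''=(1-\varepsilon\cc)gv\ne0$. The vectors $v'$ and $v''$ lie in opposite eigenspaces, so $\mathrm{e}(v'',v')\ne0$.

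Given $m$, choose $\ell$ with $\gamma_\ell$ close to $\cc h$. Modulo $p^m$ we have $\beta(\gamma_\ell^2)=0$ and $\kappa_\ell(\sigma_\ell)=\varepsilon v$. Applying \eqref{duality} with $n=\ell\ell'$ and varying $\ell'$ gives
\[
C\cdot\mathrm{e}(\mathrm{ev}_{h''}\kappa_\ell,\mathrm{ev}_{h''}\beta)\equiv0\pmod{p^m}\qquad\text{for all }h''\in\mathcal{N}.
\]
Put $\sigma=g\sigma_\ell g^{-1}\in\mathcal{N}$. As $\beta$ is unramified at $\ell$, we have $\mathrm{ev}_\sigma\beta=0$. Frobenius acts on tame inertia by $\Nm\ell\equiv-1$, so $\kappa_\ell(\cc\sigma_\ell\cc)=-\varepsilon v$, and hence $\mathrm{ev}_\sigma\kappa_\ell=\varepsilon v''$. Subtracting the congruences for $h''=h'\sigma$ and $h''=h'$ gives $C\cdot\mathrm{e}(v'',v')\equiv0\pmod{p^m}$. This is false for large $m$. \qed

\section{The Pfaffian formula}\label{final}

\subsection{Proof of Theorem \ref{A}}
Choose a basis $\beta_1,\dots,\beta_s$ of $\Sel$ and put $w_0=\beta_1\wedge\dots\wedge\beta_s$. Given $\lambda$, let $M$ be the alternating matrix indexed by $\{1,\dots,s\}\sqcup S$ with
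\[
M_{ij}=0,\qquad M_{i\p}=\lambda_\p(\loc_\p\beta_i),\qquad M_{\p\q}=\Omega(\lambda_\p,\lambda_\q).
\]
Let $M[\Sigma]$ be its principal submatrix on $\{1,\dots,s\}\sqcup\Sigma$. Expanding the definition gives
\[
\Pf M[\Sigma]=\pm\Pf_\Sigma(w_0)(\lambda),
\]
where the Pfaffian of a matrix of odd size is zero.

For $\mu\in N^*$ vanishing on $\loc(\Sel)$, use \eqref{lagr} to choose a class $x(\mu)\in\Sel^S$ with localization $\Omega(\mu,\cdot)+\mu$, depending linearly on $\mu$. The classes in $\Sel^S$ whose residue at each $\p$ lies in $L\lambda_\p$ are then uniquely of the form
\[
x_u=\sum_iu_i\beta_i+x\Big(\sum_\p u_\p\lambda_\p\Big),
\]
where $u$ is a row vector with $(uM)_i=0$ for $1\le i\le s$. Taking $\widetilde\lambda_\p$ in the chosen complement, we have
\[
\partial_\p x_u=u_\p\lambda_\p,\qquad(x_u,\widetilde\lambda_\p)_\p=(uM)_\p .
\]
So $u\mapsto x_u$ identifies $\ker M[\Sigma]$ with $\Sel_\Sigma(\lambda)$.

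Let $\Sigma$ be indefinite and write $\kappa_\Sigma(\lambda)=x_u$. If $u\ne0$, then $M[\Sigma]$ has corank one by Theorem \ref{kolyvagin}. The kernel of such a matrix is spanned by the vector of signed Pfaffians of the submatrices obtained by deleting one row and the same column. So there is $C\in L$ with $u_\p=\pm C\Pf M[\Sigma\setminus\{\p\}]$ for $\p\in\Sigma$. Expansion along a row gives $(uM)_\p=\pm C\Pf M[\Sigma\cup\{\p\}]$ for $\p\notin\Sigma$. If $u=0$, the same holds with $C=0$. By Theorem \ref{laws}, there is thus a scalar $C_\Sigma(\lambda)$ such that
\begin{equation}\label{star}
\sqrt{\nu_S/\nu_{\Sigma'}}\cdot\PP_{\Sigma'}(\lambda)\doteq C_\Sigma(\lambda)\cdot\Pf_{\Sigma'}(w_0)(\lambda)\qquad\text{for all }\Sigma'=\Sigma\triangle\{\p\},\ \p\in S.
\end{equation}

Every definite $\Sigma'$ occurs in \eqref{star}, and $L$ may be replaced by any finite extension. So the multilinear form $\PP_{\Sigma'}$ vanishes at all zeros of $\Pf_{\Sigma'}(w_0)$ over $\overline L$. A non-zero multilinear form is square-free. By the Nullstellensatz and a comparison of degrees,
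\[
\sqrt{\nu_S/\nu_{\Sigma'}}\cdot\PP_{\Sigma'}=c(\Sigma')\cdot\Pf_{\Sigma'}(w_0)\qquad\text{for some }c(\Sigma')\in L.
\]

Let $\mathcal{B}$ be the set of definite $\Sigma'$ with $\Pf_{\Sigma'}(w_0)\neq0$. Fix $\lambda$ at which none of these forms vanishes. If $\Sigma_1,\Sigma_2\in\mathcal{B}$ differ in two primes, then \eqref{star} gives $c(\Sigma_1)\doteq c(\Sigma_2)$. For arbitrary $\Sigma_1\ne\Sigma_2$ in $\mathcal{B}$, pick $\p\in\Sigma_1\triangle\Sigma_2$. The quadratic identity for Pfaffians \cite{DW} reads
\[
\Pf M[\Sigma_1]\cdot\Pf M[\Sigma_2]=\sum_{\q\in\Sigma_1\triangle\Sigma_2,\ \q\ne\p}\pm\Pf M[\Sigma_1\triangle\{\p,\q\}]\cdot\Pf M[\Sigma_2\triangle\{\p,\q\}].
\]
So some $\Sigma_1\triangle\{\p,\q\}$ lies in $\mathcal{B}$ and is closer to $\Sigma_2$. By induction $c(\Sigma_1)\doteq c(\Sigma_2)$.

We take $w=c(\Sigma_1)w_0$ for any $\Sigma_1\in\mathcal{B}$, choosing $\Sigma_1=S$ if $S\in\mathcal{B}$. If $\mathcal{B}$ is empty, any $w$ will do. \qed

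\subsection{Proof of Theorem \ref{B}}
We use the explicit Waldspurger and Gross--Zagier formulas \cite{CST}. For $r$ even, $\PP_\emptyset\neq0$ if and only if $L(A/E,\chi,1)\ne0$. For $r$ odd, $y\ne0$ if and only if $L'(A/E,\chi,1)\ne0$.

In the first case, Theorem \ref{A} for $\Sigma=\emptyset$ gives $\Pf_\emptyset(w)\ne0$. So $s=0$ and $w\doteq\sqrt{\nu_S/\nu_\emptyset}\cdot\PP_\emptyset$.

In the second case, $y$ spans $\Sel$ by Theorem \ref{kolyvagin}. Comparing Theorem \ref{A} for $\{\p\}$ with Theorem \ref{laws} for $\emptyset$ gives $\loc_\p w\doteq\sqrt{\nu_S/\nu_\emptyset}\cdot\loc_\p y$ for all $\p\in S$. If some $\loc_\p y$ is non-zero, then $w\doteq\sqrt{\nu_S/\nu_\emptyset}\cdot y$. Otherwise $\Pf_S=0$ and both sides of the formula vanish. \qed

\subsection{Proof of Theorem \ref{C}}
(a) Start with $\fc=1$, and choose each $\lambda_\p$ trivial on $F_\p^\times$. Then $\PP_S(\lambda)$ only depends on $\PP_S^-$. Each $\lambda_\p(a-c\tau_\p)$ is a non-constant function of $(a:c)\in\mathbb{P}^1(F_\p)$, and by Lemma \ref{unique}
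\[
\cF:=\cF_S(\tau_\psi)=f_S\Big(\bigotimes_\p\lambda_\p(a-c\tau_{\psi,\p})\Big).
\]
The Steinberg representation is absolutely irreducible modulo $p$ \cite{BL}. So $f_S$ is injective and $\cF\ne0$.

Choose a good prime $\fl\neq\ell_0$, inert in $E$, with $F_\fl=\Q_l$ for an odd prime $l\nmid|\G_1|$. Then $\varprojlim_n\G_{\fl^n}=\Delta\times\Z_l$ with $\Delta$ finite of order prime to $l$. For large $n$, Cornut and Vatsal \cite{CV} show that each character of $\Delta$ extends to a character of conductor $\fl^n$ and analytic rank at most one. All its extensions of conductor $\fl^n$ are Galois conjugate, and the non-vanishing of $\PP_\emptyset$ or $y$ is stable under conjugation. So all characters of conductor $\fl^n$ have analytic rank at most one.

For such a character, $\PP_S(\lambda)=\sum_t\chi(t)\cF(tv_n)$, where $v_n$ is a vertex of the tree at $\fl$ at distance $n$ from the $T_\fl$-fixed vertex $v_0$. Suppose that these sums vanish for all large $n$ and all $\chi$ of conductor $\fl^n$. Fix $t\in T(\A^\infty)$. By Fourier inversion, for $v$ far from $v_0$, the value $\cF(tv)$ only depends on the neighbour of $v$ in the direction of $v_0$.

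Modulo $p^m$, the function $v\mapsto\cF(tv)$ is invariant under a cocompact lattice in $\PGL_2(F_\fl)$. A high power of a suitable hyperbolic element of this lattice moves any given oriented edge to one that is far from $v_0$ and points away from it. Hence all neighbours of any vertex have the same value modulo $p^m$, for every $m$. By strong approximation, $\cF$ is constant on each fibre of the reduced norm that meets $T(\A^\infty)\PGL_2(F_\fl)$. Every fibre does, because $\fl$ is inert. So $\eta\cF=0$, a contradiction.

(b) Put $E_0=\Q(\sqrt{-3})$. The prime $11$ splits in $F$ and is inert in $E_0$, so the hypotheses of Section \ref{setting} hold with $\n^\pm=1$. The value $L(A/E,1)$ is the product of the central values of the twists of $X_0(11)$ by the discriminants $1$, $5$, $-3$ and $-15$. These are approximately $0.254$, $2.838$, $1.684$ and $0.753$ (see \cite{MRT}). By Theorem \ref{B}, $s=0$ and $\PP_S$ is a multiple of $\Omega_{\p_1\p_2}$.

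Identify both $N_{\p_i}$ with the plane $N_0=\widehat A(E_{0,11})\otimes L$. The tensor $\Omega_{\p_1\p_2}$ is canonical. The group $\Gal(E/E_0)$ exchanges the two primes, so $\Omega_{\p_1\p_2}$ lies in $\wedge^2N_0$. It is also fixed by complex conjugation, which has determinant $-1$ on $N_0$. Hence $\Omega_{\p_1\p_2}=0$. \qed

\end{document}
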